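\documentclass[leqno,final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\veps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\ii}{{\mathbf i}}

\begin{document}

\title{Almost sure polynomial stability of acoustic wave scattering in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with wave-number-explicit estimates for the Helmholtz equation in two- and three-dimensional random media which are neither weakly perturbed nor nontrapping. In a deterministic medium, even a smooth one, the stability constant can grow exponentially with the wave number $k$. We prove that randomness rules this out. If the refractive index has $C^{1,s}$ sample paths and its fluctuations at each length scale are at least a power of that scale, then almost surely the stability constant is bounded by a polynomial in $k$, simultaneously for all $k\ge1$. No frequency is excluded, the fluctuations may have any amplitude, and the background may trap rays stably. Lognormal Mat\'ern fields of smoothness greater than one are covered. We first show that the Green's function of a medium without large eigenvalue clusters connects any two regions in a bounded number of steps. We then deduce that, in a random medium on a torus, every high-frequency eigenfunction has at least polynomially small mass in any given open set. Estimates for the impedance problem and for scattering in the whole space follow.
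\end{abstract}

\section{Introduction}\label{sec-1}

When the material through which a wave travels is known only statistically, its properties are modeled by random coefficients. The analysis of any numerical method for such a model starts from a bound for the solution in terms of the data. For time-harmonic waves the decisive issue is how this bound depends on the frequency, because it enters the mesh constraints and the error constants. Polynomial dependence is a standard hypothesis in that analysis; see, e.g., \cite{MS}.

We study the Helmholtz problem
\begin{alignat}{2}\label{eq1.1}
-\Delta u-k^2\alpha(\omega,\cdot)^2u&=f&&\qquad\mbox{in }D,\\
\p_\nu u+\ii k\alpha(\omega,\cdot)u&=g&&\qquad\mbox{on }\p D,\label{eq1.2}
\end{alignat}
in a bounded Lipschitz domain $D\subset\R^d$, $d=2,3$, together with its counterpart in $\R^d$. The refractive index is given in terms of a real random field $\eta$ by
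\begin{equation}\label{eq1.3}
n:=\alpha^2=\Phi(\eta),
\end{equation}
where $\Phi$ is smooth on an open interval $J\ni0$, with $\Phi>0$, $\Phi'>0$ and $\Phi(0)=1$. The choice $\Phi(t)=(1+\veps t)^2$ gives the model $\alpha=1+\veps\eta$ of Feng, Lin and Lorton \cite{FLL}, and $\Phi(t)=e^t$ gives lognormal media.

Existing polynomial bounds restrict either the medium or the frequency. The estimates of \cite{FLL} require $\veps=O(k^{-1})$. Pembery and Spence \cite{PS} allowed fluctuations independent of $k$ by assuming that almost every realization is nontrapping; see also \cite{GPS}. For general smooth media there is Burq's bound $e^{Ck}$ \cite{Burq}, and exponential growth does occur along a sequence of wave numbers in the radial examples of Ralston \cite{Ralston}. Lafontaine, Spence and Wunsch \cite{LSW} proved that a polynomial bound holds for any scatterer once a set of wave numbers of small measure is removed. Similarly, averaging over the medium as in \cite{Wegner} shows that a given $k$ is unlikely to lie very close to a resonance. Neither argument says whether exponentially narrow resonances are present in a typical medium. Ray theory does not exclude them, since stable closed rays persist under small smooth perturbations.

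In this paper we show that they are absent. We assume that $\eta$ has $C^{1,s}$ paths for some $s>0$ and that it is {\em nondegenerate}, which means that its fluctuations at scale $r$ are at least of order $r^\beta$ for some finite $\beta$ (Definition \ref{def:nd}). We prove that, almost surely,
\begin{equation}\label{eq1.4}
\norm{u}_{H^1(D)}\le C(\omega)\,k^N\bigl(\norm f_{L^2(D)}+\norm g_{L^2(\p D)}\bigr)
\qquad\mbox{for all }k\ge1\mbox{ and all }f,g.
\end{equation}
The exponent depends on the realization only through bounds for $\eta$. In particular, an arbitrarily small random perturbation of any prescribed finite smoothness reduces exponential trapping to polynomial trapping. To our knowledge, \eqref{eq1.4} is the first polynomial bound for random media that holds at every frequency with no smallness or nontrapping hypothesis. It comes from a statement about eigenfunctions which is of independent interest: on a torus, almost surely, every normalized eigenfunction with a large wave number $k$ has norm at least $k^{-N}$ on a given open set. Lower bounds of this kind are known for mean-field random matrices \cite{RV}. The recent delocalization theorems \cite{BDH,OpenAI} concern a different situation, namely weak stationary disorder on a homogeneous lattice.

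The mechanism is Mott's principle \cite{Mott} that trapped and extended states cannot coexist at one energy in the presence of disorder. Suppose that an eigenfunction is negligible on an open set $U$. Call a point {\em dark} if a source placed there produces a negligible field on $U$. By differentiating with respect to the medium we show that the eigenfunction lives on the dark set, and that so does the field of every source in the dark set. A dimension count then forces the dark set to fill a substantial volume. Such a set can emit so many beams toward $U$ that only an abnormally large cluster of eigenvalues could block them all, and large clusters are improbable. The origins of the individual tools are indicated where they are used.

Section \ref{sec-2} contains the hypotheses and some local estimates for the Helmholtz operator. In Section \ref{sec-3} we prove the deterministic spreading property of the Green's function. All probabilistic arguments are given in Section \ref{sec-4}. In Section \ref{sec-5} we combine these results to obtain the main theorems: Theorem \ref{thm:torus} on eigenfunctions, Theorem \ref{thm:main} on \eqref{eq1.1}--\eqref{eq1.2}, and Theorem \ref{thm:scat} on scattering in $\R^d$.

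\section{PDE analysis}\label{sec-2}

\subsection{Preliminaries}\label{sec-2.1}
We write $\norm{\cdot}_S$ for the norm of $L^2(S)$, omitting $S$ when it is the whole domain, and $(\cdot,\cdot)$ for the unweighted inner product or the duality pairing. Fix $\phi_*\in C_c^\infty((-1,1)^d)$ with $0\le\phi_*\le1$ and $\phi_*=1$ on $[-\frac12,\frac12]^d$. A {\em bump of size} $r=2^{-j}$ is a function $\phi(x)=\phi_*((x-z)/r)$ with $z\in r\mathbb Z^d$. At every point, some bump of each size equals one.

\begin{definition}\label{def:nd}
A continuous random field $\eta$ is nondegenerate on an open set $O$ if there are $\beta,C_*,r_*>0$ with the following property. For each bump $\phi$ of size $r\le r_*$ supported in $O$, there is a real random variable $\xi_\phi$ whose conditional law given $\eta-\xi_\phi\phi$ has a density bounded by $C_*r^{-\beta}$.
\end{definition}

For such a bump and any Borel set $\mathcal B$ of functions, conditioning gives
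\begin{equation}\label{eq:line}
\PP(\eta\in\mathcal B)\le C_*r^{-\beta}\sup_{\zeta}\bigl|\{t\in\R;\ \zeta+t\phi\in\mathcal B\}\bigr|.
\end{equation}

\begin{remark}\label{rem:ex}
(a) A Gaussian field is nondegenerate if the Cameron--Martin norms of the bumps satisfy $\norm\phi_{CM}\le Cr^{-\beta}$. Indeed, its coordinate along $\phi$ has variance $\norm\phi_{CM}^{-2}$ and is independent of the remainder. A Mat\'ern field of smoothness $\beta$ has Cameron--Martin space $H^{\beta+d/2}$, so it is nondegenerate. Its paths are locally $C^{1,s}$ for $s<\min\{1,\beta-1\}$.

(b) The series $\delta\sum_\phi r^\beta\xi_\phi\phi$ over all bumps of size $r\le1$, with independent $\xi_\phi$ uniform on $[-1,1]$, is nondegenerate for any $\delta>0$. Its $C^m$ norm is $O(\delta)$ for $m<\beta$.

(c) Adding a deterministic or independent field preserves nondegeneracy.
\end{remark}

Fix $s\in(0,1)$ and $M\ge1$. We denote by $\cA_M(O)$ the convex set of functions whose $C^{1,s}(\overline O)$ norm is at most $M$ and whose values are at distance at least $1/M$ from $\R\setminus J$.

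Until Section \ref{sec-5.2} we work on the torus $\T^d=\R^d/\mathbb Z^d$ with $\eta\in\cA:=\cA_M(\T^d)$, and functions are real unless stated otherwise. We let $K$ be a power of two and put
\[
L:=-\Delta-k^2n,\qquad K\le k\le2K.
\]
The constants $c,C>0$ may depend on all fixed parameters, but not on $K$, $k$ or $\eta\in\cA$. All statements in Sections \ref{sec-2}--\ref{sec-4} are understood for $K$ larger than such a constant.

\subsection{Wave-number-explicit local estimates}\label{sec-2.2}
A small ball of fixed radius is nontrapping, whatever happens outside it. The next lemma records this through Rellich's identity and a bound of Morrey--Campanato type (cf. \cite{PV}). We write $x=(x_1,x')$ and use the energy density
\[
e(w):=|\p_1w|^2-|\nab'w|^2+k^2n|w|^2,
\]
which satisfies, also for complex $w$,
\begin{equation}\label{eq:energy}
\p_1e(w)=-2\operatorname{Re}\bigl(\p_1\bar w\,Lw+\nab'\cdot(\p_1\bar w\,\nab'w)\bigr)+k^2\p_1n\,|w|^2.
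\end{equation}

\begin{lemma}\label{lem:local}
Let $B$ be a ball of sufficiently small fixed radius $r_0$.

{\rm(i)} For $w\in H^2_0(B)$ we have $K\norm w+\norm{\nab w}\le C\norm{Lw}$. For $f\in L^2(B)$ there is a solution of $Lv=f$ in $B$ with $\norm v_B\le CK^{-1}\norm f_B$.

{\rm(ii)} If $\norm w_B+K^{-1}\norm{Lw}_B\le1$, $x\in\frac12B$ and $K^{-1}\le t\le r_0/4$, then
\[
\int_{B(x,t)}\bigl(w^2+K^{-2}|\nab w|^2\bigr)\le Ct,\qquad |w(x)|^2\le CK^{d-1}.
\]
\end{lemma}

\begin{proof}
Center $B$ at the origin. The first claim in (i) follows from
\[
2\Bigl(Lw,\,x\cdot\nab w+\frac{d-1}2w\Bigr)=\norm{\nab w}^2+k^2\int(n+x\cdot\nab n)w^2,
\]
and the second follows from the first by the Hahn--Banach theorem.

In (ii), a cutoff and Caccioppoli's inequality allow us to assume that $w\in H_0^2(B)$. Then $\norm{\nab w}\le CK$. Let $n_0=n(0)$, and extend $n$ from $B$ to a Lipschitz function on $\R^d$ with $|n-n_0|\le n_0/100$. Choose a smooth partition of unity $q_0+\dots+q_d=1$ in which $q_0$ vanishes for $||\xi|^2-n_0|\le n_0/10$ and, for $j\ge1$, $q_j$ is compactly supported in $\{|\xi|^2-\xi_j^2\le0.9n_0\}$. Put $w_j=q_j(-\ii\nab/k)w$. The commutators of these multipliers with $n$ are $O(K^{-1})$, so $\norm{Lw_j}\le CK$.

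Ellipticity gives $\norm{w_0}+K^{-1}\norm{\nab w_0}\le CK^{-1}$. On each hyperplane $x_1=\mathrm{const}$, the integral of $e(w_1)$ is comparable to that of $K^2|w_1|^2+|\nab w_1|^2$, and by \eqref{eq:energy} it is at most $CK^2$. The same holds for $w_j$ in the direction $x_j$. Integration over slabs of width $2t$ proves the first bound. The second follows from the first with $t=K^{-1}$ and from the interior estimate $|w(x)|^2\le CK^d\int_{B(x,1/K)}(w^2+K^{-4}|Lw|^2)$, valid for $d\le3$.
\end{proof}

We shall often make a solution small on a set by imposing a controlled number of linear conditions. The device is familiar from numerical homogenization \cite{MP}. {\em Grid cubes} are the dyadic cubes of side $\delta_0/K$, where $\delta_0$ is a small fixed power of two.

\begin{lemma}\label{lem:avg}
Let $V$ be a union of grid cubes, and let $w$ be $H^2$ near $V$ with mean zero on each of them. For $t\ge K^{-1}$ and $V_t=\{x;\,\dist(x,V^c)\ge t\}$,
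\[
K^2\norm w_{V_t}+K\norm{\nab w}_{V_t}\le C\norm{Lw}_V+CK^2e^{-Kt}\norm w_V.
\]
\end{lemma}

\begin{proof}
Let $\varphi=K\min\{t,\dist(\cdot,V^c)\}$ and $\chi=e^\varphi-1$. Testing with $\chi^2w$ gives
\[
\norm{\chi\nab w}\le CK\norm{e^\varphi w}_V+CK^{-1}\norm{e^\varphi Lw}_V.
\]
On a grid cube, either $e^\varphi\le2$ or $\max e^\varphi\le C\min\chi$. Poincar\'e's inequality on the cubes of the second kind yields $K\norm{e^\varphi w}_V\le2K\norm w_V+C\delta_0\norm{\chi\nab w}$. For small $\delta_0$ the two inequalities imply the claim.
\end{proof}

Next we construct approximate solutions that travel across a slab. The norm of $L^2(\T^{d-1})$ at fixed $x_1$ is denoted by $\norm\cdot'$.

\begin{lemma}\label{lem:beam}
There are $c_0,a_0>0$ with the following property. Let $p_0,p_1$ be functions on $\T^{d-1}$ with frequencies in $|\xi'|_\infty\le c_0K/4$, and put $\cE=\norm{p_0}'+K^{-1}\norm{p_1}'$. For any $t_0$ there is a function $b$ on the slab $|x_1-t_0|\le a_0$ such that $b=p_0$ and $\p_1b=p_1$ at $x_1=t_0$, and
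\begin{equation}\label{eq:beam1}
\norm{\p_1^jb}'\le CK^j\cE\quad(j=0,1,2),\qquad\norm{Lb}'\le CK^{1-s/2}\cE.
\end{equation}
If in addition $p_0=0$ and $\norm{p_1}_{\T^{d-1}\setminus Z}\le\cE$ for a nonempty closed set $Z$, then for $x_1\ge t_0$
\begin{equation}\label{eq:beam2}
K\norm{\vartheta^{3/2}b}'+\norm{\vartheta^{3/2}\p_1b}'\le C\cE,\qquad
\vartheta:=\Bigl(\dist(x',Z)-\frac{x_1-t_0}{50}\Bigr)_+.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=K^{s/4-1}$. Let $n^\sharp$ be obtained from $n$ by a smooth even cutoff to the frequencies $|\xi'|\le1/\tau$. Then $n^\sharp$ is uniformly Lipschitz, and
\[
|n-n^\sharp|\le C\tau^{1+s}\le CK^{-1-s/2},\qquad
|n^\sharp(x_1,x'+\ii y)-n^\sharp(x)|\le C|y|\quad(|y|\le\tau).
\]
Let $\Pi$ be the projection onto the frequencies $|\xi'|_\infty\le c_0K$. We define $b$ by the initial data and the following ordinary differential equation in the range of $\Pi$:
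\[
\p_1^2b+\Delta'b+k^2\Pi(n^\sharp b)=0.
\]
In this proof $e$ is formed with $n^\sharp$. For small $c_0$, the integral $\int e(w)\,dx'$ is comparable to $(\norm{\p_1w}'+K\norm w')^2$ on the range of $\Pi$. The translate $b_y=b(x_1,x'+\ii y)$ solves the equation with translated coefficient. By \eqref{eq:energy}, the logarithmic derivative of $\int e(b_y)\,dx'$ is therefore $O(1+K|y|)$.

Taking $y=0$ gives the first bound in \eqref{eq:beam1}. For $y=\pm\tau e_j$ the initial data grow by at most the factor $e^{c_0K\tau/4}$, so $\norm{b_y}'\le Ce^{c_0K\tau/3}\cE$ if $a_0$ is small. Hence the part of $b$ with $|\xi'|_\infty\ge c_0K/2$ is $O(e^{-c_0K^{s/4}/6}\cE)$. The same bound then holds for $(1-\Pi)(n^\sharp b)$, and the second estimate in \eqref{eq:beam1} follows.

For \eqref{eq:beam2}, write $\nab'b$ as a smooth multiplier at scale $c_0K$ applied to $b$. Commuting with a Lipschitz function $\chi$ gives
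\[
\norm{\chi\nab'b}'\le C_dc_0K\norm{\chi b}'+C\operatorname{Lip}(\chi)\norm b'.
\]
We use this with $\chi=\vartheta$ and $\chi=\vartheta^{3/2}$. It shows that $H:=\int\vartheta^3e(b)\,dx'$ controls the square of the left side of \eqref{eq:beam2} up to an error $C\cE^2$. Together with \eqref{eq:energy} it also gives
\[
H'\le-\frac3{50}\int\vartheta^2e(b)\,dx'+6\norm{\vartheta\p_1b}'\norm{\vartheta\nab'b}'+CH+C\cE^2\le CH+C\cE^2,
\]
provided $c_0$ is small. Since $H(t_0)\le C\cE^2$, Gronwall's inequality applies.
\end{proof}

From now on we take $r_0\le a_0/2$. We let $\ell$ be the smallest power of two above $400\,(c_0K)^{-1}\log K$, and call the closed dyadic cubes of side $\ell$ {\em cells}. Across a cell, smallness propagates at a polynomial cost.

To see this we use a theorem of Logunov and Malinnikova \cite{LM}. Let $W$ solve $\nab\cdot(\mathsf A\nab W)=0$ in a box $\mathcal O$, with $\mathsf A$ symmetric, uniformly elliptic and Lipschitz. Let $E,E'\subset\mathcal O$ be at distance at least $\delta$ from $\p\mathcal O$, with $|E|\ge\delta$. Then
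\begin{equation}\label{eq:LM}
\sup_{E'}|W|\le C\bigl(\sup_E|W|\bigr)^{\gamma}\bigl(\sup_{\mathcal O}|W|\bigr)^{1-\gamma},
\end{equation}
where $C$ and $\gamma\in(0,1)$ depend only on $\mathcal O$, $\delta$ and the ellipticity and Lipschitz constants.

\begin{lemma}\label{lem:small}
For all $A,N$ there is $N'$ such that the following holds for each cell $Q$. If $\norm w_{9Q}\le K^A$, $\norm{Lw}_{9Q}\le K^{-N'}$, and $|w|\le K^{-N'}$ on a subset of $Q$ of measure at least $|Q|/2$, then $|w|\le K^{-N}$ on $3Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local} we may subtract a function bounded by $CK^{-N'}$ and assume that $Lw=0$ in $9Q$. Then $|w|\le K^{A+C}$ on $7Q$. As in \cite{BM} we add a variable. If $x_Q$ is the center of $Q$, then $W(y,t)=w(x_Q+\ell y)e^{k\ell t}$ solves $\Delta_yW+\p_t(n\,\p_tW)=0$. Apply \eqref{eq:LM} in $(-\frac72,\frac72)^d\times(-2,2)$, and note that $e^{k\ell}\le K^C$.
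\end{proof}

\subsection{An averaging estimate}\label{sec-2.3}
The last lemma of this section limits the concentration of many orthogonal solutions on a small set. It is a wave analogue of the velocity averaging lemmas of kinetic theory \cite{GLPS,DL}.

\begin{lemma}\label{lem:vel}
Let $B$ be a ball of radius $r_0$, and let $\psi_1,\dots,\psi_m$ be solutions of $L\psi=0$ that are orthonormal in $L^2(B)$. If $E\subset\frac14B$ and $|E|\ge K^{-d}$, then
\[
\int_E\sum_{l=1}^m\psi_l^2\le Cm^{1/2}K^{(d-1)/2}|E|^{17/32}.
\]
\end{lemma}

\begin{proof}
Put $h=1/k$ and $R=|E|^{-1/8}$, so that $R\ge1$ and $hR^2\le1$. For $x\in\frac13B$ and $|z|\le2R$ define
\[
F(x,z)=\sum_l\psi_l(x)\psi_l(x+hz),\qquad F_*=|F|+|\nab_zF|+h|\nab_xF|.
\]
Apply Lemma \ref{lem:local}(ii) in the variable $y$ to $\sum_l\psi_l(x)\psi_l(y)$ and to $\sum_lh\nab\psi_l(x)\psi_l(y)$, and then integrate in $x$. Orthonormality and Caccioppoli's inequality give
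\begin{equation}\label{eq:Fstar}
\iint F_*^2\,dz\,dx\le CmK^{d-1}R.
\end{equation}
The Helmholtz equations for the two factors become
\[
(\Delta_z+n(x+hz))F=0,\qquad (h\Delta_x-2\nab_x\cdot\nab_z)F=k\bigl(n(x+hz)-n(x)\bigr)F.
\]

Take a smooth partition of unity $\{\chi_j\}$ on $\frac14B$ at scale $c/R$, with bounded overlap and supports in $\frac13B$. Let $n_j$ be a value of $n$ on $\operatorname{supp}\chi_j$, and let $m_j^2$ be the part of the integral \eqref{eq:Fstar} with $x\in\operatorname{supp}\chi_j$. Put $F_j=\chi_j(x)\chi(z/R)F$, where $\chi\in C_c^\infty(B(0,2))$ and $\chi(0)=1$. Since $n$ is Lipschitz, the product rule gives
\begin{gather*}
\norm{F_j}+R\norm{(\Delta_z+n_j)F_j}\le Cm_j,\\
(h\Delta_x-2\nab_x\cdot\nab_z)F_j=g_0+\nab_x\cdot g_1,\qquad\norm{g_0}\le CRm_j,\quad\norm{g_1}\le CR^{-1}m_j.
\end{gather*}
Let $\hat F_j(\zeta,\xi)$ be the Fourier transform in $(x,z)$. It follows that
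\[
\int_{|\zeta|\ge R^2}\int\mathsf w\,|\hat F_j|^2\,d\xi\,d\zeta\le Cm_j^2,\qquad
\mathsf w:=1+R^2(|\xi|^2-n_j)^2+R^2\Bigl(\frac{\xi\cdot\zeta}{|\zeta|}-\frac{h|\zeta|}2\Bigr)^2.
\]
For $d=2,3$ and all $t>0$ and $a\in\R$, the set $\{||\xi|^2-n_j|\le t,\ |\xi_1-a|\le t\}$ has measure at most $Ct^{3/2}$. Summing over $t=2^l/R$, $l\ge0$, we get $\int\mathsf w^{-1}d\xi\le CR^{-3/2}$.

Split $F_j(\cdot,0)=F_j^++F_j^-$ into the frequencies $|\zeta|\ge R^2$ and $|\zeta|<R^2$. The Cauchy--Schwarz inequality in $\xi$ gives $\norm{F_j^+}\le CR^{-3/4}m_j$. With the weight $1+(|\xi|^2-n_j)^2$ it gives $\norm{F_j(\cdot,0)}\le Cm_j$, so $|F_j^-|\le CR^dm_j$ by Bernstein's inequality. We integrate over $E\cap\operatorname{supp}\chi_j$, sum over $j$ and use \eqref{eq:Fstar}:
\[
\int_EF(x,0)\,dx\le Cm^{1/2}K^{(d-1)/2}\bigl(|E|^{1/2}R^{-1/4}+|E|R^{d+1/2}\bigr).
\]
By the choice of $R$, both terms in parentheses are at most $|E|^{17/32}$.
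\end{proof}

\section{Spreading of the reduced Green's function}\label{sec-3}

This section is deterministic. Its aim is to show that the Green's function links every cell to a given open set through a bounded number of polynomially large entries.

Let $0=\lambda_0<\lambda_1\le\cdots$ and $u_a$ be the eigenvalues and eigenfunctions of $-\Delta u_a=\lambda_anu_a$ on $\T^d$, with $(nu_a,u_b)=\delta_{ab}$. By the min-max principle, $\lambda_a$ is comparable to $a^{2/d}$. We fix an eigenvalue $\lambda_i=k^2\in[K^2,4K^2]$, write $u=u_i$, and assume, for some fixed $A,\kappa>0$, that
\begin{gather}\label{eq:gap}
|\lambda_a-\lambda_i|\ge K^{-A}\qquad\mbox{for all }a\ne i,\\
\#\{a;\ |\lambda_a-\lambda_i|\le K^{1-s/4}\}\le K^{d-1-\kappa}.\label{eq:count}
\end{gather}
Both conditions are verified for random media in Section \ref{sec-4.1}. The reduced Green's operator $Gf:=\sum_{a\ne i}(\lambda_a-\lambda_i)^{-1}(f,u_a)u_a$ is symmetric and satisfies
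\begin{equation}\label{eq:G}
LGf=f-(f,u)nu,\qquad GLw=w-(w,nu)u.
\end{equation}
By \eqref{eq:gap} its norm from $L^2$ to $H^2$ is at most $CK^{A+2}$. Thus its kernel $x\mapsto G(x,\cdot)\in L^2$ is continuous, with $\norm{G(x,\cdot)}\le CK^{A+2}$.

\begin{definition}\label{def:conf}
For unions of cells $X\subset Y$ we write $X\prec Y$ if $|G(x,y)|\le K^{-20}$ for all $x\in X$ and almost all $y\notin Y$.
\end{definition}

We first show that such a set $Y$ is much larger than $X$, unless $X$ is already large.

\begin{lemma}\label{lem:grow}
Fix $0<\varrho\le r_0/4$. If $X\prec Y$ and $x_0\in X$, then
\[
|Y\cap B(x_0,4\varrho)|\ge\frac c{\log K}\,|X\cap B(x_0,\varrho)|^{15/16}.
\]
\end{lemma}

\begin{proof}
Let $B=B(x_0,r_0)$, $E=X\cap B(x_0,\varrho)$ and $v=|Y\cap B(x_0,4\varrho)|$. Let $\cS\subset L^2(B)$ be the closed space of solutions of $L\psi=0$. We find a subspace of $\cS$ whose elements are small on $E$, and bound its codimension from both sides.

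Put $t=(A+10)K^{-1}\log K$, which is comparable to $\ell$. For $\varrho'\in[2\varrho,3\varrho]$ consider the shell $S=\{\varrho'\le|x-x_0|\le\varrho'+K^{-1}\}$. Let $V$ be the union of the grid cubes within distance $t$ of $S\cap Y$. Enlarging each cell by $2t$ multiplies its volume by at most $C$. Averaging over $\varrho'$, we can therefore choose $S$ with $|V|\le Ctv$. Let $\chi$ be a radial cutoff which drops from one to zero across $S$. Let $\cS_0$ consist of those $\psi\in\cS$ that have mean zero on each grid cube of $V$ and satisfy $(\chi\psi,nu)=0$. Its codimension $m$ satisfies
\begin{equation}\label{eq:mup}
m\le1+CK^{d-1}v\log K.
\end{equation}
For $\psi\in\cS_0$ with $\norm\psi_B=1$ and $x\in E$, \eqref{eq:G} gives $\psi(x)=(G(x,\cdot),L(\chi\psi))$. The function $L(\chi\psi)$ is supported in $S$ and has norm at most $CK^2$. By Lemma \ref{lem:avg}, its norm on $S\cap Y$ is at most $CK^{-A-8}$. On $S\setminus Y$ we have $|G(x,\cdot)|\le K^{-20}$. Hence
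\begin{equation}\label{eq:S0}
|\psi(x)|\le\norm\psi_B\qquad\mbox{for all }\psi\in\cS_0,\ x\in E.
\end{equation}

On the other hand, $\cS$ contains functions that are large at any given $x\in\frac14B$. Apply Lemma \ref{lem:beam} with $t_0=x_1$, $p_1=0$, and $p_0$ the $L^2$-normalized Dirichlet kernel of the cube $|\xi'|_\infty\le c_0K/4$, centered at $x'$. By Lemma \ref{lem:local}, $b$ can be corrected to an exact solution $\psi_x$ in $B$, and the correction is $O(K^{(d-1-s)/2})$ pointwise on $\frac12B$. Thus
\[
\norm{\psi_x}_B\le C,\qquad\psi_x(x)\ge cK^{(d-1)/2},\qquad|\psi_x(x\pm\tfrac\ell2e_2)|\le CK^{(d-1)/2}/\log K.
\]
As $E$ contains a cell, it contains two points $x$ and $\tilde x=x+\frac\ell2e_2$. No nontrivial combination of $\psi_x$ and $\psi_{\tilde x}$ satisfies \eqref{eq:S0}. So $m\ge2$, and the term $1$ in \eqref{eq:mup} may be dropped at the cost of a factor two.

Finally, let $\psi_1,\dots,\psi_m$ be an orthonormal basis of $\cS\ominus\cS_0$. Evaluation at $x\in E$ has squared norm at least $cK^{d-1}$ on $\cS$ and at most $1$ on $\cS_0$. Therefore $\sum_l\psi_l^2\ge cK^{d-1}$ on $E$. Lemma \ref{lem:vel} now gives $m\ge cK^{d-1}|E|^{15/16}$, and we compare this with \eqref{eq:mup}.
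\end{proof}

A large set radiates in every coordinate direction. This is where \eqref{eq:count} is needed.

\begin{lemma}\label{lem:move}
Fix $0<a\le a_0$. If $X\prec Y$ and $|X\cap B(x_0,a/50)|\ge K^{-\kappa/2}$, then $Y$ meets each of the balls $B(x_0\pm ae_j,a/10)$.
\end{lemma}

\begin{proof}
By symmetry we consider $B'=B(x_0+ae_1,a/10)$. Suppose that $Y\cap B'=\emptyset$.

{\em Step 1: sources.} Among the cells of $X$ that meet $B(x_0,a/50)$, at least $K^{-\kappa/2}\ell^{1-d}$ have their centers on one hyperplane $x_1=t_0$. Let $Z$ be the union of their cross sections. At the center of each cross section place a copy of the $\lceil12\log K\rceil$-fold convolution power of the uniform probability density on $[-\delta,\delta]^{d-1}$, where $\delta=12/(c_0K)$. These copies have disjoint supports in $Z$. Their Fourier transforms are, up to phases, powers of $\prod_j\sin(\delta\xi_j)/(\delta\xi_j)$. Consequently, if $p$ is a linear combination of them with $\norm p'=1$ and $p^\flat$ is its part with $|\xi'|_\infty\le c_0K/4$, then $\norm{p-p^\flat}'\le K^{-10}$.

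Let $t_1=t_0+\sigma$ with $\sigma=c_1/K$, where $c_1$ is a small constant. Define the layers $g_j=p(x')\delta_{t_j}(x_1)$ for $j=0,1$. They are supported in $X$ and bounded in $H^{-1}$. Put $\theta=K^{1-s/4}$. Since $K^{-\kappa/2}\ell^{1-d}>2K^{d-1-\kappa}$, by \eqref{eq:count} we can choose $p$ so that $g_0$ and $g_1$ annihilate every eigenfunction whose eigenvalue is within $\theta$ of $\lambda_i$. Then $w_j:=Gg_j\in H^1$ solves $Lw_j=g_j$, and $|w_j|\le K^{-20}$ a.e. on $B'$.

{\em Step 2: beams.} Let $b_j$ be given by Lemma \ref{lem:beam} with data $(0,-p^\flat)$ at $x_1=t_j$, so that $\cE$ is comparable to $K^{-1}$. Put $v_j=\mathbf 1_{\{x_1>t_j\}}\chi(x_1)b_j$, where $\chi$ drops smoothly from one to zero on $[t_0+\frac{49}{50}a,\,t_0+a]$. The commutator $[L,\chi]b_j$ has norm at most $C$. Outside $B'$ it is supported where $\vartheta\ge a/50$, so its norm there is at most $CK^{-1}$ by \eqref{eq:beam2}. With \eqref{eq:beam1} we obtain $\norm{v_j}\le CK^{-1}$ and
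\begin{equation}\label{eq:vj}
Lv_j=g_j+f_j+f_j'+f_j'',
\end{equation}
where $f_j$ vanishes outside $B'$ and
\[
\norm{f_j}\le C,\qquad\norm{f_j'}\le CK^{-s/2},\qquad\norm{f_j''}_{H^{-1}}\le CK^{-10}.
\]
Let $G_\theta$ be the part of the sum defining $G$ with eigenvalues farther than $\theta$ from $\lambda_i$. Then $w_j=G_\theta g_j$, and $G_\theta L$ is bounded on $L^2$. Moreover $G_\theta$ has norm at most $C/\theta$ on $L^2$ and at most $CK/\theta$ from $H^{-1}$ to $L^2$. Applying $G_\theta$ to \eqref{eq:vj}, and then using $Lw_j=g_j$, we find
\[
\norm{w_j}\le CK^{s/4-1},\qquad\norm{w_j}_{H^1}\le CK.
\]

{\em Step 3: reciprocity.} Pair \eqref{eq:vj} with $w_{1-j}$. The preceding bounds give
\[
(v_j,g_{1-j})=(g_j,w_{1-j})+O(K^{-1-s/4}).
\]
Since $G$ is symmetric, $(g_0,w_1)=(g_1,w_0)$. Thus $(v_0,g_1)-(v_1,g_0)=O(K^{-1-s/4})$. But $(v_1,g_0)=0$, because $v_1$ vanishes at $x_1=t_0$. By Taylor's formula and \eqref{eq:beam1}, $(v_0,g_1)=-\sigma(\norm{p^\flat}')^2+O(K\sigma^2)$, whose modulus is at least $c_1/(2K)$ for small $c_1$. This is a contradiction.
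\end{proof}

\begin{theorem}\label{thm:spread}
For each nonempty open set $U\subset\T^d$ there is an integer $m$, independent of $K$, with the following property. If \eqref{eq:gap}--\eqref{eq:count} hold and $\emptyset\ne X_0\prec X_1\prec\dots\prec X_m$, then $X_m$ meets $U$.
\end{theorem}

\begin{proof}
Choose $a\le r_0$ and $x_*$ with $B(x_*,3a)\subset U$. Choose $q$ with $d(15/16)^q<\kappa/2$. Let $x_0\in X_j$. We apply Lemma \ref{lem:grow} $q$ times, starting from the radius $4^{-q}a/50$ and a volume of at least $K^{-d}$. This gives $|X_{j+q}\cap B(x_0,a/50)|\ge K^{-\kappa/2}$. By Lemma \ref{lem:move}, $X_{j+q+1}$ meets each ball $B(x_0\pm ae_l,a/10)$. If $\dist(x_0,x_*)\ge3a$, then all points of one of these balls are closer to $x_*$ than $x_0$ is, by at least $(\frac1{\sqrt3}-\frac16-\frac1{10})a>a/4$. Hence $U$ is reached after a bounded number of repetitions.
\end{proof}

\section{Probabilistic estimates for the eigenvalues and eigenfunctions}\label{sec-4}

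In this section $\eta$ is nondegenerate on $\T^d$, and all assertions concern realizations that belong to $\cA$. We vary the medium along lines $t\mapsto\zeta+t\phi$, where $\phi$ is a bump, and a prime denotes $d/dt$. The values of $t$ for which the medium is in $\cA$ form an interval $I$ of length at most $2M$. On a fixed neighborhood of $I$ we have $c\phi\le n'\le C\phi$ and $|n''|\le C$.

\subsection{Eigenvalue gaps and clusters}\label{sec-4.1}
The first lemma is a quantitative form of the generic simplicity of eigenvalues \cite{Uhl}.

\begin{lemma}\label{lem:gap}
There is $A$ such that, outside an event of probability at most $K^{-1}$, \eqref{eq:gap} holds for every $\lambda_i\in[K^2,4K^2]$.
\end{lemma}

\begin{proof}
Fix $i\le CK^d$ and a line. By Ky Fan's principle, $S(t):=\lambda_0+\dots+\lambda_i$ is the minimum of $\operatorname{tr}(\mathsf M_t^{-1}\mathsf S)$ over the subspaces of $H^1$ of dimension $i+1$. Here $\mathsf S$ is the stiffness matrix and $\mathsf M_t$ is the mass matrix with weight $n$. For a fixed subspace, the first two derivatives of this trace are at most $C$ times the trace itself. Hence $S$ has Lipschitz constant at most $K^{d+3}$, and for small $\tau>0$
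\[
H(t):=K^{d+3}\tau^2-S(t+\tau)-S(t-\tau)+2S(t)\ge0\quad\mbox{on }I,\qquad\int_IH\,dt\le CK^{d+3}\tau^2.
\]

Suppose that a medium in $\cA$ has $\lambda_i\in[K^2/2,4K^2]$ and $\lambda_{i+1}-\lambda_i\le\epsilon\le1$. Put $v_+=u_i$ and choose $y$ with $v_+(y)^2\ge c$. Let $v_-$ be a normalized combination of $u_i$ and $u_{i+1}$ with $v_-(y)=0$. Both functions have $C^{1/2}$ norm at most $CK^2$. So for a bump of size $r=K^{-5}$ with $\phi(y)=1$,
\[
\norm{\nab v_+}^2\int n'v_+^2-\norm{\nab v_-}^2\int n'v_-^2\ge r^d.
\]
We bound $S(t\pm\tau)$ using the trial spaces spanned by $u_0,\dots,u_{i-1},v_\pm$. At $t$ their traces are at most $S(t)+\epsilon$, and the derivatives of the traces are $-\sum_{a<i}\lambda_a\int n'u_a^2-\norm{\nab v_\pm}^2\int n'v_\pm^2$. Thus $H(t)\ge\tau r^d-2\epsilon=\epsilon$ for $\tau=3\epsilon r^{-d}$.

On any line, the set where $H\ge\epsilon$ has measure at most $K^C\epsilon$. We apply \eqref{eq:line}, sum over $i$ and over the bumps of size $r$, and take $\epsilon=K^{-A}$ with $A$ large.
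\end{proof}

To bound clusters we combine Wegner's averaging \cite{Wegner} with the resampling idea of Combes, Germinet and Klein \cite{CGK}. A bump is not a perturbation of finite rank, but it acts as one on quasimodes.

\begin{lemma}\label{lem:count}
There is $\kappa\in(0,1)$ such that, outside an event of probability at most $CK^{-\kappa}$, \eqref{eq:count} holds for every $\lambda_i\in[K^2,4K^2]$.
\end{lemma}

\begin{proof}
Put $\mu=s/4$, $\kappa=\mu/(12(d+\beta+1))$ and $\Lambda=K^{d-1-2\kappa}$. We use bumps of one size $r$, comparable to $K^{-3\kappa}$. Fix $k\in[K,2K]$. For $\theta$ comparable to $K^{1-\mu}$, let $\cN(\theta)$ be the number of eigenvalues within $\theta$ of $k^2$.

{\em Step 1: averaging.} Let $\cN_\phi(\theta)$ be the sum of $\int\phi u_a^2$ over these eigenvalues. Then $\cN(\theta)\le C\sum_\phi\cN_\phi(\theta)$. Along a line, each $\lambda_a$ is Lipschitz and nonincreasing. For almost every $t$, the sum of $-\lambda_a'$ over an eigenspace equals that of $\lambda_a\int n'u_a^2$. At most $CK^d$ eigenvalues enter the window, so
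\begin{equation}\label{eq:weg}
\int_I\cN_\phi(\theta)\,dt\le CK^{d-2}\theta\le CK^{d-1-\mu}.
\end{equation}

{\em Step 2: resampling.} We claim that the counting functions of two media in $\cA$ on the same line satisfy
\begin{equation}\label{eq:rank}
\widetilde\cN(C_1\theta)\ge\cN(\theta)-\Lambda.
\end{equation}
On the span of the eigenfunctions counted by $\cN(\theta)$ we have $\norm{Lw}\le C\theta\norm w$. Surround $\operatorname{supp}\phi$ by a shell of grid cubes of diameter $Cr$ and thickness $10K^{-1}\log K$. Require $w$ to have mean zero on each of these cubes. This imposes at most $CK^{d-1}r^{d-1}\log K\le\Lambda$ conditions. Let $\chi$ be zero inside and one outside the shell, with a transition of width $K^{-1}$ in its middle. Lemma \ref{lem:avg} gives
\[
\norm{L(\chi w)}+\norm{L((1-\chi)w)}\le C\theta\norm w.
\]
By Lemma \ref{lem:local}(i), $\norm{(1-\chi)w}\le C\theta K^{-1}\norm w\le\frac12\norm w$. Hence $w\mapsto\chi w$ is injective and $\norm{L(\chi w)}\le C\theta\norm{\chi w}$. Since $\chi w$ vanishes on $\operatorname{supp}\phi$, the last inequality also holds for the second medium. The spectral theorem yields \eqref{eq:rank}.

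{\em Step 3: iteration.} Let $\cF_\phi$ be the $\sigma$-algebra generated by $\eta-\xi_\phi\phi$, and let $q=\lceil9/\mu\rceil$. Define events, which do not depend on $k$, by
\[
\Omega_0=\{\eta\in\cA\},\qquad\Omega_{j+1}=\Omega_j\cap\bigcap_\phi\bigl\{\PP(\Omega_j\,|\,\cF_\phi)\ge K^{-\mu/3}\bigr\}.
\]
Then $\PP(\Omega_0\setminus\Omega_q)\le qr^{-d}K^{-\mu/3}\le CK^{-\kappa}$. For $0\le j\le q$ put $\theta_j=2C_1^jK^{1-\mu}$ and
\[
E_j=\Omega_{q-j}\cap\{\cN(\theta_j)\ge(q+1-j)\Lambda\}.
\]
Fix $j<q$. Let $H_\phi\in\cF_\phi$ be the event that $\PP(\Omega_{q-j-1}\,|\,\cF_\phi)\ge K^{-\mu/3}$ and that the line through $\eta$ in the direction $\phi$ contains a medium in $\cA$ with $\cN(\theta_j)\ge(q+1-j)\Lambda$. Clearly $E_j\subset H_\phi$. By \eqref{eq:rank}, $H_\phi\cap\Omega_{q-j-1}\subset E_{j+1}$, so $\PP(H_\phi)\le K^{\mu/3}\PP(E_{j+1})$. Conditioning on $\cF_\phi$ and using \eqref{eq:weg}, we obtain
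\begin{align*}
\PP(E_j)&\le\frac C\Lambda\sum_\phi\E\bigl(\mathbf 1_{H_\phi}\mathbf 1_{\Omega_0}\,\cN_\phi(\theta_j)\bigr)\\
&\le\frac C\Lambda\,r^{-d-\beta}K^{d-1-2\mu/3}\,\PP(E_{j+1})\le K^{-\mu/3}\PP(E_{j+1}).
\end{align*}
Thus $\PP(E_0)\le K^{-3}$. A union bound over the integers $k^2\in[K^2,4K^2]$ finishes the proof, since $(q+1)\Lambda\le K^{d-1-\kappa}$.
\end{proof}

\subsection{Dark cells}\label{sec-4.2}
We now make Mott's principle quantitative. Fix an open dyadic cube $U$, and take $A$ from Lemma \ref{lem:gap}. For an eigenvalue $\lambda_i=k^2\in[K^2,4K^2]$ satisfying \eqref{eq:gap}, with $u$ and $G$ as in Section \ref{sec-3}, put
\[
\rho(x):=\norm{G(x,\cdot)}_U=\sup\bigl\{|Gf(x)|;\ f\in L^2(U),\ \norm f=1\bigr\}.
\]
In this subsection $\psi$ always denotes $Gf$ for such an $f$. Powers $K^C$ do not depend on the parameters $N$ and $N'$.

\begin{lemma}\label{lem:mott}
For every $N$ there is $N'$ such that, outside an event of probability at most $K^{-1}$, the following hold for all these eigenvalues.

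{\rm(i)} If $\norm u_U\le K^{-N'}$, then $\rho\,|u|\le K^{-N}$ on $\T^d$.

{\rm(ii)} Suppose that $\rho\le K^{-N'}$ on a cell $Q$, that $x\in Q$ and $\dist(x,y)\ge\ell$, and that $|u|\le K^{-N'}$ on $B(y,\ell)$. Then $\rho(y)|G(x,y)|\le K^{-N}$.
\end{lemma}

\begin{proof}
{\em Step 1: small quantities have small derivatives.} Let $F$ be either $u|_U\in L^2(U)$ or the restriction of $G$ as an operator from $L^2(U)$ to $C(Q)$. The resolvent of $-n^{-1}\Delta$ has norm at most $K^C$ from $L^2$ to $H^2$ on the circle of radius $K^{-A}/2$ about $\lambda_i$. The eigenprojection and $G$ are given by contour integrals over this circle. Hence, along a line, $F$ is smooth and $\norm{F''}\le K^C$ within distance $K^{-C}$ of each $t\in I$ at which $\lambda_i\in[K^2,4K^2]$ and \eqref{eq:gap} holds. Here the sign of $u$ is chosen continuously.

Consider those $t$ at which, in addition, $\norm F\le\epsilon$ and $\norm{F'}\ge\sigma$, where $\sigma\le1$. By Taylor's formula, two such points at distance less than $\sigma K^{-C}$ are at distance at most $4\epsilon/\sigma$. They therefore form a set of measure at most $K^C\epsilon\sigma^{-2}$. Let $r$ and $\sigma$ be negative integer powers of $K$, chosen below, and let $\epsilon=K^{-N'}$ with $N'$ large in terms of their exponents. By \eqref{eq:line} and a union bound, outside an event of probability at most $K^{-1}$,
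\begin{equation}\label{eq:generic}
\norm F\le\epsilon\quad\Longrightarrow\quad\norm{F'}\le\sigma
\end{equation}
for all $i$, all cells $Q$ and all bumps of size $r$.

{\em Step 2: the derivatives.} Differentiating $Lu=0$ and $(nu,u)=1$, and using \eqref{eq:G}, we get
\begin{equation}\label{eq:du}
\lambda_i'=-\lambda_i(n'u,u),\qquad u'=\lambda_iG(n'u)-\tfrac12(n'u,u)u.
\end{equation}
Differentiating $L\psi=f-(f,u)nu$ and $(\psi,nu)=0$, we get
\[
\psi'=\lambda_iG(n'\psi)+\lambda_i'G(n\psi)-(f,u)\,G\bigl((nu)'\bigr)-\bigl(\psi,(nu)'\bigr)u.
\]
By \eqref{eq:du}, the last three terms are bounded pointwise by $K^C\norm{n'u}$.

{\em Step 3: localization.} Given $y$, take a bump of size $r$ with $\phi(y)=1$. Let $w=u$ in case (i), and $w=G(x,\cdot)$ in case (ii). In case (ii) we have $\norm{n'u}\le C\epsilon$. In both cases, \eqref{eq:generic} and Step 2 give
\[
\Bigl|\int n'w\psi\Bigr|\le\sigma+K^C\epsilon\qquad\mbox{for every }\psi.
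\]
The product $w\psi$ has $C^{1/2}$ norm at most $K^C$ on $B(y,\ell/2)$. In case (ii) this follows from interior regularity, because $Lw=-u(x)nu$ on $B(y,\ell)$. Since $n'\ge0$ and $\int n'\ge cr^d$, we conclude that
\[
|w(y)\psi(y)|\le K^Cr^{1/2}+Cr^{-d}(\sigma+K^C\epsilon).
\]
Choose $r$, then $\sigma$, and then $N'$, so that the right side is at most $K^{-N}$.
\end{proof}

In the rest of this section distances are measured in the maximum norm. For an integer $N\ge20$, the {\em dark set} $\cD(N)$ is the union of the cells $Q$ with
\[
\dist(Q,U)\ge N\ell\qquad\mbox{and}\qquad\sup_Q\rho\le K^{-N}.
\]
It decreases as $N$ increases, and it never meets $U$.

\begin{theorem}\label{thm:dark}
For every $N\ge20$ there is $N'\ge N$ such that the following holds outside an event of probability at most $CK^{-1}$. If $\lambda_i\in[K^2,4K^2]$ satisfies \eqref{eq:gap} and $\norm u_U\le K^{-N'}$, then

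{\rm(a)} every cell within distance $10\ell$ of $\cD(N')$ belongs to $\cD(N)$;

{\rm(b)} $|u|\le K^{-N}$ on every cell that does not belong to $\cD(N)$;

{\rm(c)} $\cD(N')\prec\cD(N)$.
\end{theorem}

\begin{proof}
We have $\norm\psi\le K^C$, and $\norm{L\psi}_{\T^d\setminus U}\le CK^{-N'}$ by \eqref{eq:G}. So Lemma \ref{lem:small} applies to $\psi$ on every cell at distance at least $5\ell$ from $U$. Using it at most eleven times in succession proves (a).

For (b) and (c), let $Q$ be a cell that does not belong to $\cD(N)$. If $\dist(Q,U)\ge N\ell$, let $\mathcal C=\{Q\}$. Otherwise let $\mathcal C$ be a chain of at most $N+1$ adjacent cells, all at distance less than $N\ell$ from $U$, which joins a cell in $\overline U$ to $Q$. No cell of $\mathcal C$ belongs to $\cD(N)$. We claim that if $N_1$ is large in terms of $N$, and $N'\ge N_1$, then the conditions
\begin{equation}\label{eq:claim}
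\norm w\le K^C,\qquad\norm w_U+\sup_Q\rho|w|+\max_{Q'\in\mathcal C}\norm{Lw}_{9Q'}\le K^{-N_1}
\end{equation}
imply $|w|\le K^{-N}$ on $Q$.

If $\dist(Q,U)<N\ell$, this follows from Chebyshev's inequality on the first cell of the chain and from Lemma \ref{lem:small} along the chain. If $\dist(Q,U)\ge N\ell$, then $\sup_Q|\psi|>K^{-N}$ for some $\psi$. Let $N_0$ be the exponent that Lemma \ref{lem:small} provides for $N$. By that lemma, $|\psi|>K^{-N_0}$ on more than half of $Q$. There $|w|\le K^{N_0-N_1}$, and a second application of the lemma proves the claim.

Lemma \ref{lem:mott}(i) shows that $w=u$ satisfies \eqref{eq:claim} for large $N'$. This proves (b).

For (c), let $x\in\cD(N')$ and $w=G(x,\cdot)$. Take $N_2$ large in terms of $N_1$, and $N'$ large in terms of $N_2$. By (a), with $N_2$ in place of $N'$, no cell within distance $10\ell$ of a cell of $\mathcal C$ belongs to $\cD(N_2)$. Hence $x$ is farther than $10\ell$ from these cells. Moreover, by (b) at the level $N_2$, we have $|u|\le K^{-N_2}$ on $9Q'$ for each $Q'\in\mathcal C$. Thus $Lw=-u(x)nu$ has norm at most $K^{C-N_2}$ on each $9Q'$. Also $\norm w_U=\rho(x)\le K^{-N'}$, and Lemma \ref{lem:mott}(ii) bounds $\rho|w|$ on $Q$. So \eqref{eq:claim} holds, and $|G(x,\cdot)|\le K^{-N}\le K^{-20}$ on $Q$.
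\end{proof}

\section{The overall stability estimates}\label{sec-5}

\subsection{Lower bounds for the eigenfunctions}\label{sec-5.1}
Theorems \ref{thm:spread} and \ref{thm:dark} together exclude eigenfunctions that are too small on $U$.

\begin{theorem}\label{thm:torus}
Let $d\in\{2,3\}$, let $\eta$ be nondegenerate on $\T^d$, and let $U$ be a nonempty open set. For every $M$ there is a deterministic $N$ such that the following hold almost surely on the event $\{\eta\in\cA_M(\T^d)\}$.

{\rm(i)} For all but finitely many $i$,
\[
\lambda_{i+1}-\lambda_i\ge\lambda_i^{-N},\qquad\norm{u_i}_U\ge\lambda_i^{-N}.
\]

{\rm(ii)} There is $C(\omega)<\infty$ such that, for all $k\ge1$ and all complex $w\in L^2(\T^d)$,
\begin{equation}\label{eq:obs}
\norm w\le C(\omega)\,k^N\bigl(\norm{(\Delta+k^2n)w}_{H^{-2}(\T^d)}+\norm w_U\bigr).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $U$ is a dyadic cube. Take $A$ and $\kappa$ from Lemmas \ref{lem:gap} and \ref{lem:count}, and $m$ from Theorem \ref{thm:spread}. Put $N_m=20$. For $j=m,\dots,0$, let $N_{j-1}$ be the exponent that Theorem \ref{thm:dark} provides for $N_j$. The exceptional events in these results have total probability at most $CK^{-\kappa}$.

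Outside them, suppose that $\lambda_i\in[K^2,4K^2]$ and $\norm{u_i}_U\le K^{-N_{-1}}$. Since $u_i$ is normalized, Theorem \ref{thm:dark}(b) shows that $\cD(N_0)\ne\emptyset$. By part (c), $\cD(N_0)\prec\dots\prec\cD(N_m)$. Theorem \ref{thm:spread} then says that $\cD(N_m)$ meets $U$, which is impossible. As $K^{-\kappa}$ is summable over the powers of two, the Borel--Cantelli lemma gives (i).

For (ii), write $w=\sum_ac_au_a$. The $H^2$ norm is equivalent to the norm with weights $1+\lambda_a$ in this basis, so by duality
\begin{equation}\label{eq:expand}
\sum_a\Bigl|\frac{\lambda_a-k^2}{1+\lambda_a}\,c_a\Bigr|^2\le C\norm{Lw}_{H^{-2}}^2.
\end{equation}
Let $k$ be large and let $\lambda_i$ be an eigenvalue nearest to $k^2$. The gap bound in (i) gives $\norm{w-c_iu_i}\le k^C\norm{Lw}_{H^{-2}}$. The other bound in (i) gives $|c_i|\le k^C(\norm w_U+\norm{w-c_iu_i})$. This proves \eqref{eq:obs} after enlarging $N$.

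If \eqref{eq:obs} failed on a bounded range of $k$, then \eqref{eq:expand} and compactness would produce an eigenfunction vanishing on $U$. This contradicts unique continuation.
\end{proof}

\subsection{The impedance problem}\label{sec-5.2}
To use Theorem \ref{thm:torus} we embed the medium in a torus. Let $\eta$ be nondegenerate on a bounded open set $O\supset\overline D$. After a dyadic dilation, $\overline O\subset(-\frac12,\frac12)^d$. Take $\chi\in C_c^\infty(O;[0,1])$ equal to one near $\overline D$, and put
\begin{equation}\label{eq:ext}
\tilde\eta=\chi\eta+\delta\sum_\phi r^2\tilde\xi_\phi\phi.
\end{equation}
The sum runs over the bumps on $\T^d$ of size $r\le\frac14$ whose supports avoid $\overline D$. The $\tilde\xi_\phi$ are uniform on $[-1,1]$, and independent of each other and of $\eta$.

Every small bump either avoids $\overline D$ or is supported where $\chi=1$. Hence $\tilde\eta$ is nondegenerate on $\T^d$. It equals $\eta$ on $\overline D$. For suitable deterministic $\delta$ and $M'$, it belongs to $\cA_{M'}(\T^d)$ whenever $\eta\in\cA_M(O)$. Thus \eqref{eq:obs} holds for this extension, with $U=\T^d\setminus\overline D$.

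\begin{theorem}\label{thm:main}
Let $D\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain. Let $\eta$ be nondegenerate on a bounded open set $O\supset\overline D$, and let $\alpha=\Phi(\eta)^{1/2}$. For every $M$ there is a deterministic $N$ such that the following holds almost surely on the event $\{\eta\in\cA_M(O)\}$. There is $C(\omega)<\infty$ such that, for all $k\ge1$, $f\in L^2(D)$ and $g\in L^2(\p D)$, problem \eqref{eq1.1}--\eqref{eq1.2} has a unique weak solution, and
\[
\norm u_{H^1(D)}\le C(\omega)\,k^N\bigl(\norm f_{D}+\norm g_{\p D}\bigr).
\]
In particular, if almost surely $\eta\in C^{1,s}(\overline O)$ with values in $J$, then almost surely \eqref{eq1.4} holds with some finite exponent.
\end{theorem}

\begin{proof}
Constants may now depend on $\omega$. Let $u$ be a solution. Testing the equation with $u$ and taking imaginary and real parts gives
\begin{align}\label{eq:imag}
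k\norm u_{\p D}^2&\le C\bigl(\norm f_D\norm u_D+k^{-1}\norm g_{\p D}^2\bigr),\\
\norm{\nab u}_D&\le C\bigl(k\norm u_D+\norm f_D+\norm g_{\p D}\bigr).\label{eq:real}
\end{align}
Let $w$ be the extension of $u$ by zero to $\T^d$. For $v\in H^2(\T^d)$, Green's formula yields
\[
(w,Lv)=\int_Df\bar v+\int_{\p D}\bigl((g-\ii k\alpha u)\bar v-u\,\p_\nu\bar v\bigr).
\]
Hence $\norm{Lw}_{H^{-2}}\le C(\norm f_D+\norm g_{\p D}+k\norm u_{\p D})$. Since $w=0$ on $U$, \eqref{eq:obs} and \eqref{eq:imag} imply
\[
\norm u_D\le Ck^N\bigl(\norm f_D+\norm g_{\p D}+(k\norm f_D\norm u_D)^{1/2}\bigr).
\]
Young's inequality and \eqref{eq:real} give the estimate with the exponent $2N+2$. Existence and uniqueness follow by the Fredholm alternative. For the last assertion, let $M$ run through the positive integers.
\end{proof}

\begin{remark}
Treating a complex change of $k$ as a change of $f$ and $g$, we see that the homogeneous problem has only the zero solution when $\operatorname{Re}k\ge1$ and $|\operatorname{Im}k|\le c(\omega)(\operatorname{Re}k)^{-N-1}$. So almost surely there is no sequence of resonances approaching the real axis faster than every power. Also, by Remark \ref{rem:ex}, for each integer $m\ge2$ the media that satisfy a polynomial bound for all $k\ge1$ are dense among the positive $C^m$ media.
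\end{remark}

\subsection{Scattering in the whole space}\label{sec-5.3}
We finally replace \eqref{eq1.2} by the Sommerfeld radiation condition. Randomness is needed only in a ball outside which the medium does not bend rays back. We write $B_R=B(0,R)$.

We use the following consequence of \cite[Proposition 2.2]{Burq}. If $u$ is an outgoing solution of $\Delta u+k^2u=0$ in $|x|>R$ and $k$ is large, then
\begin{equation}\label{eq:burq}
\norm u_{\p B_{4R}}^2\le C\Bigl|\operatorname{Im}\int_{\p B_{4R}}\bar u\,\p_ru\Bigr|+Ce^{-ck}\int_{\p B_{2R}}\bigl(|u|^2+|\nab u|^2\bigr).
\end{equation}

\begin{theorem}\label{thm:scat}
Let $d\in\{2,3\}$ and $0<R_0<R$. Let $\eta$ vanish outside $B_R$ and be nondegenerate on a neighborhood of $\overline{B_{R_0}}$. For every $M$ there is a deterministic $N$ such that the following holds almost surely on the event that $\eta\in\cA_M(\R^d)$ and $2n+x\cdot\nab n\ge1/M$ for $|x|\ge R_0$. There is $C(\omega)<\infty$ such that, for all $k\ge1$ and $f\in L^2(B_R)$, the outgoing solution of $-\Delta u-k^2nu=f$ in $\R^d$ satisfies
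\[
\norm u_{H^1(B_R)}\le C(\omega)\,k^N\norm f.
\]
\end{theorem}

\begin{proof}
On bounded ranges of $k$ the estimate follows from uniqueness and Fredholm theory, so let $k$ be large. Put $\mathcal U=\norm u_{B_{7R}}$ and $\mathcal X=\norm u_{B_{7R}\setminus B_{4R}}$. By Green's formula, the flux in \eqref{eq:burq} is at most $\norm f\,\mathcal U$. The moduli of the Hankel functions are decreasing, so $\mathcal X\le C\norm u_{\p B_{4R}}$. With interior estimates near $\p B_{2R}$ we obtain
\begin{equation}\label{eq:X}
\mathcal X\le C(\norm f\,\mathcal U)^{1/2}+Ce^{-ck}\,\mathcal U.
\end{equation}

Next, for $v\in H^2_0(B_{6R}\setminus\overline{B_{R_0}})$ and $\tau\ge1$ we have the Carleman estimate
\begin{equation}\label{eq:carl}
\norm{|x|^\tau v}\le C\norm{|x|^\tau Lv}.
\end{equation}
Indeed, let $t=\log|x|$ and $w=|x|^{\tau+(d-2)/2}v$. The operator $-|x|^2L$ becomes $S-2\tau\p_t$, where
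\[
S=\p_t^2+\tau^2-\tfrac14(d-2)^2+\Delta_{\mathbb S^{d-1}}+k^2e^{2t}n
\]
is symmetric on the cylinder $\R\times\mathbb S^{d-1}$. The cross term in $\norm{Sw-2\tau\p_tw}^2$ equals $2\tau k^2\int e^{2t}(2n+x\cdot\nab n)|w|^2$, which proves \eqref{eq:carl}.

Choose $R_0<R_1<R_2<R_3<R$ such that $\eta$ is nondegenerate near $\overline{B_{R_3}}$. Apply \eqref{eq:carl} to $u$ times a cutoff equal to one for $R_1\le|x|\le5R$. With Caccioppoli's inequality we get
\[
\norm u_{B_{5R}\setminus B_{R_2}}\le Ck(6R/R_2)^\tau(\norm f+\mathcal X)+Ck(R_1/R_2)^\tau\,\mathcal U.
\]
Now use the extension \eqref{eq:ext} with $D=B_{R_3}$. Apply \eqref{eq:obs} to $u$ times a cutoff that is supported in $B_{R_3}$ and equals one on $B_{R_2}$. This gives $\norm u_{B_{R_2}}\le Ck^N(\norm f+\norm u_{B_{R_3}\setminus B_{R_2}})$. Altogether,
\[
\mathcal U\le Ck^{N+1}\bigl((6R/R_2)^\tau(\norm f+\mathcal X)+(R_1/R_2)^\tau\,\mathcal U\bigr).
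\]
Choose $\tau$ so that $(R_2/R_1)^\tau=k^{N+2}$. The last term is then absorbed, and $(6R/R_2)^\tau$ is a fixed power of $k$. By \eqref{eq:X} and Young's inequality, $\mathcal U\le Ck^{N_1}\norm f$ for a deterministic $N_1$. Caccioppoli's inequality bounds the gradient.
\end{proof}

\begin{remark}
The exponents produced by the proofs are large, and we make no claim about their optimal values. We also prove only that $C(\omega)$ is finite, not that it has finite moments. Under the last hypothesis of Theorem \ref{thm:main}, polynomial mean-square estimates therefore hold after discarding a single event of arbitrarily small probability, which does not depend on $k$. Whether they hold without discarding any event is not decided here.
\end{remark}

\end{document}
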